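\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Man}{\mathcal{M}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sb}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\title{\textbf{Controlling the nonlinear Schr\"odinger equation using observers: large data and arbitrary time on compact manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
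The back and forth observer method, analysed by Haine and Ramdani \cite{HR} for linear conservative systems, rests on a contraction property of damped evolutions. We apply this idea, for high frequencies and small data, to the internal control of the nonlinear Schr\"odinger equation on a compact manifold without boundary. For large data, exact controllability has been known since Dehman, G\'erard and Lebeau \cite{DGL}, but only in a time which depends on the size of the data. We prove that, under the geometric control condition, any two states can be joined in any positive time. The result holds for every smooth metric, in every dimension $d\ge2$, and for every real polynomial gauge invariant nonlinearity, whatever its sign and degree. On surfaces it holds in the energy space.

\medskip\noindent
{\bf Keywords:} Exact controllability - Observers - Nonlinear Schr\"odinger equation - Geometric control condition - Random waves

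\medskip\noindent
{\bf Mathematics Subject Classification (2020):} Primary: 93B05. Secondary: 35Q55 - 58J47 - 93B53
\end{abstract}

\section{Introduction}

This paper determines the time needed to control a nonlinear Schr\"odinger equation with large data. Let $\Man$ be a smooth compact Riemannian manifold without boundary, of dimension $d\ge2$, and let $G$ be a real polynomial of degree $n\ge1$. We consider
\begin{equation}\label{nls}
i\dot u+\Delta u=G(|u|^2)u+h,
\end{equation}
where the control $h$ is supported in an open set $\omega\subset\Man$. We assume the \emph{geometric control condition}:
\begin{equation}\label{gcc}
\text{there is $L>0$ such that every geodesic of length $L$ meets $\omega$.}
\end{equation}

Under \eqref{gcc}, the linear equation is exactly controllable in every time, by a theorem of Lebeau \cite{Leb} (see Laurent \cite{Lau3} for the present setting). Small data can be treated by perturbation, as in Rosier and Zhang \cite{RZ} or Capistrano Filho, Rosier and Zhang \cite{CRZ}. Large data were treated by Dehman, G\'erard and Lebeau \cite{DGL} for defocusing equations on surfaces, and by Laurent \cite{Lau1,Lau2} in dimension one and on some three-dimensional manifolds. The unique continuation property which \cite{DGL} assumes in addition to \eqref{gcc} is the subject of Loyola \cite{Loy}. These proofs wait until a damped solution has become small, so their control time grows with the data. To our knowledge, it has remained open whether this waiting time is necessary. Recent large data results in arbitrary time concern other problems: Lipschitz or logarithmic nonlinearities in Zhang and Li \cite{ZL}, and bilinear controls in one dimension in Nersesyan \cite{Ner} and Buffe, Duca and Robert \cite{BDR}.

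We now recall the principle used in Section \ref{sec-exact}. Let $A_0$ be skew-adjoint, let $C_0$ be bounded, and assume that $(A_0,C_0)$ is exactly observable in time $\tau$. The forward and backward observers are governed by the damped semigroups $\T^\pm$ generated by $\pm A_0-C_0^*C_0$. The round trip $\Lb_\tau=\T^-_\tau\T^+_\tau$ is a strict contraction, so that
\begin{equation}\label{neumann}
(I-\Lb_\tau)^{-1}=\sum_{k\ge0}\Lb_\tau^k .
\end{equation}
This yields the reconstruction formula of Ramdani, Tucsnak and Weiss \cite{RTW}, which is dual to Russell's construction of controls \cite{Rus}. Haine and Ramdani \cite{HR}, like C\^indea, Micu and Tucsnak \cite{CMT} for controls, showed how to use \eqref{neumann} for a perturbed system, in their case a discretized one, without proving that this system is observable. They compare finitely many iterates with those of the damped reference system, use the fact that damping preserves regularity, and choose the number of iterations according to the accuracy required.

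Our error estimate in Subsection \ref{sub-error} has a similar pattern, with the nonlinearity as the perturbation. We show that \emph{no waiting time is needed} (Theorem \ref{th-main}). The series \eqref{neumann} handles high frequencies and small data. What remains is a large smooth state, on which damping has almost no effect in a short time. We remove it in two steps.
\begin{itemize}
\item From $\omega$ we feed a random wave of frequency $N\gg1$, which crosses $\Man$ along geodesics and is absorbed on its return. Through the nonlinearity, its mean intensity acts on the state as a potential. In this way the state is multiplied by $e^{i\phi}$, where $\phi$ is the average over directions of any function which is constant along geodesics outside $\omega$.
\item Among these functions $\phi$ we find a random one for which the resulting state behaves like high frequency noise. The nonlinear damped equation extinguishes such a state in a time as short as we please.
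\end{itemize}
On a curved manifold, high frequency waves form caustics, at which the nonlinearity cannot in general be treated as a perturbation. We avoid them by Gaussian concentration, which converts $L^2$ estimates for the damped equation into $L^\infty$ estimates for all the iterates.

Several other ideas are borrowed. The use of a large auxiliary trajectory is Coron's return method \cite{Cor}. Fast oscillations are used to create new control directions by Sarychev \cite{Sar}, and fast multiplication by a phase is a tool of bilinear control, see Duca and Nersesyan \cite{DN}. Control of the high frequencies in a uniform time goes back to Dehman and Lebeau \cite{DL} for waves. The smoothing effect of a first order damping is due to Aloui \cite{Alo}, and we prove it by Doi's method \cite{Doi}. Bounds on random waves by concentration are in Burq and Lebeau \cite{BL}, and transfer to high frequencies by noise is used against blow-up by Flandoli, Galeati and Luo \cite{FGL}.

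The letter $M$ stands for constants whose value may change, and which never depend on $N$ or on the random variables. Section \ref{sec-exact} states the main theorem and reduces it to an approximate controllability result for smooth data. Section \ref{sec-approx} proves that result: it gives an error estimate for random perturbations (Subsection \ref{sub-error}) and applies it to the two steps above (Subsections \ref{sub-phase} and \ref{sub-decay}). Three technical lemmas are proved in the Appendix.

\section{Exact controllability}\label{sec-exact}

Set $\Lambda=(1-\Delta)^{1/2}$ and $\|f\|_\sigma=\|\Lambda^\sigma f\|_{L^2}$. We write $|f|_\infty$ for the supremum of $|f|$ in space, or in space and time, and $L^pH^\sigma$ for $L^p(I;H^\sigma(\Man))$ on the current time interval $I$. Let $(e_j)$ be a real orthonormal basis with $-\Delta e_j=\lambda_j^2e_j$, and let $\Pi_R$ be the spectral projection on $\{\Lambda\le R\}$. For $R\ge1$ its rank is at most $MR^d$, and its norm from $L^2$ to $L^\infty$ is at most $MR^{d/2}$.

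After multiplying $u$ by $e^{iG(0)t}$, we may assume that $G(0)=0$. Renaming the control, we write \eqref{nls} as
\begin{equation}\label{eq}
\dot u=i\Delta u+F(u)+h,\qquad F(u)=-iG(|u|^2)u .
\end{equation}
We shall use Moser's inequality and one of its consequences: for $\sigma\ge0$ and $l\in\mathbb N$,
\begin{gather}
\|f_1f_2\|_\sigma\le M\big(|f_1|_\infty\|f_2\|_\sigma+\|f_1\|_\sigma|f_2|_\infty\big),\label{moser}\\
\|F(U+z)-F(U)\|_l\le M\big(1+\|U\|_{C^l}+|z|_\infty\big)^{2n}\|z\|_l.\label{tame}
\end{gather}

Let $S\Man$ be the unit cotangent bundle, $\varphi_t$ the geodesic flow and $X$ its generator. Functions on $\Man$ are regarded as functions on $S\Man$, and functions on $S\Man$ as symbols homogeneous of degree zero. By \eqref{gcc} and compactness, we can fix a real $\chi\in C_c^\infty(\omega)$ such that
\begin{equation}\label{chi}
\int_0^L\chi^2(\varphi_t\xi)\,dt\ge1,\qquad\forall\xi\in S\Man .
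\end{equation}
An integration by parts shows that $q=\int_0^L(1-t/L)\,\chi^2\circ\varphi_t\,dt$ satisfies
\begin{equation}\label{escape}
Xq+\chi^2\ge1/L .
\end{equation}
Recall that if a pseudodifferential operator $Q$ has principal symbol $|\xi|^\sigma b$, with $b$ of degree zero, then $i[-\Delta,Q]$ has principal symbol $2|\xi|^{\sigma+1}Xb$.

\subsection{Statement of the main result}

Let $s>\frac d2-\frac1{2n}$, and fix a finite $p>2n$ with $s>\frac d2-\frac1p$. Solutions are taken in
$$
\mathcal X_T=C([0,T];H^s(\Man))\cap L^p(0,T;L^\infty(\Man)).
$$
This is the class in which Burq, G\'erard and Tzvetkov \cite{BGT} prove local existence and uniqueness.

\begin{theorem}\label{th-main}
Let $d\ge2$, let $G$ be a real polynomial of degree $n\ge1$, let $s>\frac d2-\frac1{2n}$, and assume \eqref{gcc}. For every $T>0$ and all $u_0,u_1\in H^s(\Man)$, there is a control $h\in L^\infty(0,T;H^s(\Man))$, supported in $[0,T]\times\omega$, such that \eqref{nls} has a solution $u\in\mathcal X_T$ with
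$$
u(0)=u_0,\qquad u(T)=u_1 .
$$
\end{theorem}

The case $d=2$, $s=1$ is the setting of \cite{DGL}.

\begin{corollary}
On a compact surface, under \eqref{gcc} alone, equation \eqref{nls} is globally exactly controllable in $H^1(\Man)$ in every time $T>0$.
\end{corollary}

\begin{remark}
The equation may be focusing or supercritical, and the uncontrolled solution issued from $u_0$ may blow up before time $T$. We do not treat $d=1$ or manifolds with boundary, we do not estimate the cost of the control, and we do not claim that \eqref{gcc} is necessary.
\end{remark}

\subsection{Proof of Theorem \ref{th-main}}

For $0<\delta\le1$, consider the forward and backward observers with gain $1/\delta$:
$$
\Sb^\pm_t=\exp\big(t(\pm i\Delta-\delta^{-1}\chi^2)\big),\qquad \Lb_\delta=\Sb^-_\delta\Sb^+_\delta .
$$
The operators $\Sb_t^\pm$ are contractions of $L^2$. By Gronwall's lemma they are bounded on each $H^\sigma$, uniformly for $0\le t\le\delta\le1$. We first show that, at high frequencies, the contraction rate does not depend on $\delta$.

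\begin{proposition}\label{prop-L}
There is $\eta<1$ such that, for every $\delta\in(0,1]$, one can find $R$ with
$\|\Lb_\delta(I-\Pi_R)\|_{\mathcal L(H^s)}\le\eta$.
Moreover, $I-\Lb_\delta$ is invertible on $H^s$.
\end{proposition}

\begin{proof}
Let $Q$ be self-adjoint of order $-1$, with principal symbol $q/(2|\xi|)$, and let $z(t)=\Sb^+_tz_0$. By \eqref{escape} and G\aa rding's inequality,
$$
\frac d{dt}\langle Qz,z\rangle\ge\frac1{2L}\|z\|_0^2-\|\chi z\|_0^2-M\delta^{-1}\|z\|_{-1/2}^2 .
$$
We integrate over $(0,\delta)$. Since $\|z(t)\|_0$ is nonincreasing and $\int_0^\delta\|\chi z\|_0^2\,dt=\frac\delta2(\|z_0\|_0^2-\|z(\delta)\|_0^2)$, we get
$$
\|\Lb_\delta z_0\|_0^2\le\|z(\delta)\|_0^2\le\frac L{L+1}\|z_0\|_0^2+M\delta^{-1}\|z_0\|^2_{-1/2}.
$$
The operator $\Lambda^s\chi^2\Lambda^{-s}-\chi^2$ has order $-1$. By Duhamel's formula, $\Lambda^s\Lb_\delta\Lambda^{-s}-\Lb_\delta$ is therefore bounded from $H^{-1}$ to $L^2$. The first assertion follows, for $R$ large, with any fixed $\eta\in(\sqrt{L/(L+1)},1)$.

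Consequently $I-\Lb_\delta$ is the sum of an invertible operator and one of finite rank, and it suffices to prove that it is injective. If $\Lb_\delta z_0=z_0$, then $\|z(\delta)\|_0=\|z_0\|_0$. Hence $\chi z=0$ on $(0,\delta)$ and $z(t)=e^{it\Delta}z_0$. The set $\{\chi\ne0\}$ satisfies \eqref{gcc}, so $(i\Delta,\chi)$ is exactly observable in time $\delta$ \cite{Leb,Lau3}. Thus $z_0=0$.
\end{proof}

\begin{proposition}\label{prop-exact}
The following hold, with solutions of \eqref{eq} in $\mathcal X_\delta$ and controls in $C([0,\delta];H^s)$ supported in $\omega$.
\begin{enumerate}
\item Every $u_0\in H^s$ can be steered to a smooth state in any sufficiently small time $\delta$.
\item For each $\delta\in(0,1]$ there is $\varepsilon_\delta>0$ such that every $u_0$ with $\|u_0\|_s\le\varepsilon_\delta$ can be steered to $0$ in time $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
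Let $y\in H^s$. In the first case we set
$$
z_0=\sum_{k\ge0}\big(\Lb_\delta(I-\Pi_R)\big)^ky,\qquad y_1=\Lb_\delta\Pi_Rz_0 ,
$$
and in the second case $z_0=(I-\Lb_\delta)^{-1}y$, $y_1=0$. In both cases $y=(I-\Lb_\delta)z_0+y_1$, and $y_1$ is smooth. Put
$$
z^+(t)=\Sb_t^+z_0,\qquad z^-(t)=\Sb^-_{\delta-t}z^+(\delta),\qquad (\mathcal Ey)(t)=z^+(t)-z^-(t)+e^{it\Delta}y_1 .
$$
Then $\mathcal Ey$ solves $\dot z=i\Delta z+h$ with $h=-\delta^{-1}\chi^2(z^++z^-)$, and it goes from $y$ to $e^{i\delta\Delta}y_1$. Moreover $\|h\|_{L^1H^s}\le M\|y\|_s$, where $M$ is independent of $\delta$ in the first case.

By \cite[Theorem 1]{BGT}, $\|e^{it\Delta}y\|_{L^p(0,1;L^r)}\le M\|y\|_{1/p}$ when $\frac2p+\frac dr=\frac d2$. With the Sobolev embedding, this gives $\|e^{it\Delta}y\|_{\mathcal X_1}\le M\|y\|_s$. Hence $\|\mathcal Ey\|_{\mathcal X_\delta}\le M_0\|y\|_s$, with $M_0$ independent of $\delta$ in the first case. On the ball of radius $\varrho$ of $\mathcal X_\delta$, \eqref{moser} and H\"older's inequality give
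$$
\|F(u)-F(u')\|_{L^1H^s}\le M\delta^{1-2n/p}(\varrho^2+\varrho^{2n})\|u-u'\|_{\mathcal X_\delta}.
$$
Take $\varrho=2M_0\|u_0\|_s$. The map
$$
u\longmapsto\mathcal E\Big(u_0+\int_0^\delta e^{-it'\Delta}F(u(t'))\,dt'\Big)-\int_t^\delta e^{i(t-t')\Delta}F(u(t'))\,dt'
$$
is a contraction of this ball if $\delta$ is small (first case) or if $\varrho$ is small (second case). Its fixed point solves \eqref{eq}, starts from $u_0$ and ends at $e^{i\delta\Delta}y_1$.
\end{proof}

The last ingredient is Corollary \ref{cor-approx} below, whose proof does not use these two propositions.

\begin{proof}[Proof of Theorem \ref{th-main}]
Let $\delta=\min(1,T/6)$. By the first part of Proposition \ref{prop-exact}, we steer $u_0$ to a smooth state in time at most $\delta$. By Corollary \ref{cor-approx} with $m\ge s$, we then reach the ball $\|u\|_s\le\varepsilon_\delta$ in time at most $\delta$. By the second part of Proposition \ref{prop-exact} we reach $0$, where we remain until time $T/2$.

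In the same way, we obtain a trajectory $\tilde u$ from $\overline{u_1}$ to $0$ on $[0,T/2]$. The function $\overline{\tilde u(T-t)}$ is a controlled trajectory from $0$ to $u_1$ on $[T/2,T]$.
\end{proof}

\section{Approximate controllability of smooth states}\label{sec-approx}

We now use the observation operator $C=\Lambda^{1/2}\chi$. Let $\T$ be the semigroup generated by $A=i\Delta-C^*C$. Since $C^*Cu=\chi\Lambda\chi u$ is supported in $\omega$, every solution of the nonlinear damped equation
\begin{equation}\label{damped}
\dot u=Au+F(u)
\end{equation}
is a controlled trajectory of \eqref{eq}. Fix an integer $m>d/2$. By Lemma \ref{lem-smooth} and \eqref{moser}, equation \eqref{damped} and its variants with smooth coefficients and sources are locally well posed in $H^m$. Smooth solutions continue, and stay smooth, as long as they are bounded.

Let $d\xi$ be the uniform probability measure on the sphere $S_x\Man$. We call $\phi$ an \emph{admissible phase} if
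\begin{equation}\label{admissible}
\phi(x)=\int_{S_x\Man}a\,d\xi,\qquad a\in C^\infty(S\Man;\mathbb R),\qquad Xa=0\ \text{ over }\Man\setminus\operatorname{supp}\chi .
\end{equation}
Admissible phases form a real vector space.

\subsection{Random perturbations}\label{sub-error}

\subsubsection{Statement of the main result}

Fix $\tau>0$. For each large $N$, let $g$ be a standard Gaussian vector, of finite dimension depending on $N$. For a random variable $Y$ depending on $N$, we write $Y\prec c_N$ if
$$
(\E|Y|^r)^{1/r}\le M_{r,\varepsilon}N^\varepsilon c_N,\qquad\forall r\in[1,\infty),\ \forall\varepsilon>0 .
$$
Such bounds can be added and multiplied. They pass to the maximum of polynomially many variables which satisfy them with the same constants. They imply, for each $\varepsilon>0$, that $|Y|\le N^\varepsilon c_N$ with probability tending to one.

A \emph{random field} is a family, indexed by $N$, of smooth functions $\Psi(t,x;g)$, $t\in[0,\tau]$, $x\in\Man$, whose derivatives grow at most polynomially in $g$. We write $\Psi\in\Sc$ if
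\begin{gather}
|\Psi|_\infty\prec1,\label{S1}\\
\|\Psi\|_{L^\infty H^l}\prec N^l\quad(\forall l\in\mathbb N),\qquad
\|\dot\Psi\|_{L^\infty L^2}\prec N^2,\qquad
\sup_{|g'|=1}\|g'\cdot\nabla_g\Psi\|_{L^\infty L^2}\prec N^{-d/2}.\label{S2}
\end{gather}
By \eqref{moser} and the Leibniz rule, $\Sc$ is an algebra. It is stable under conjugation and contains the smooth functions of $(t,x)$ which are independent of $N$ and $g$.

Let $Vz=V_1z+V_2\bar z$, with $V_1,V_2$ smooth and independent of $N$ and $g$, and consider
\begin{equation}\label{linear}
\dot z=Az+Vz+\Psi .
\end{equation}
We denote by $\K\Psi$ the solution with $z(0)=0$. If $z(0)$ and $\Psi$ satisfy \eqref{S2}, then so does $z$. This follows from Lemma \ref{lem-smooth}, applied to $z$ and $g'\cdot\nabla_gz$, and from the equation for $\dot z$. By Lemma \ref{lem-conc}, we therefore have the following criterion:
\begin{equation}\label{criterion}
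\text{if $z(0)$ and $\Psi$ satisfy \eqref{S2}, and if $|\E z|_\infty\prec1$, then $z\in\Sc$.}
\end{equation}

Let $\Y=L^\infty L^2\cap L^2H^{1/2}$. By Lemma \ref{lem-smooth}, $\K$ is bounded from $L^2H^{-1/2}$ to $\Y$. If $Q(t,x)$ is a field of $\mathbb R$-linear maps of $\mathbb C$, such as the differential $F'(Z)$, we denote by $[Q]$ the norm of $z\mapsto Qz$ from $\Y$ to $L^2H^{-1/2}$. The embedding $L^{2d/(d+1)}\subset H^{-1/2}$ gives
\begin{equation}\label{mult}
[Q]\le M\|Q\|_{L^2L^{2d}}\le M\|Q\|_{L^2L^2}^{1/d}\,|Q|_\infty^{1-1/d}.
\end{equation}

Given $Z,\Phi\in\Sc$, we wish to solve
\begin{equation}\label{weq}
\dot w=Aw+F(Z+w)-F(Z)+\Phi,\qquad w(0)=0 .
\end{equation}
We introduce the iterates
\begin{equation}\label{iterates}
w_0=0,\qquad w_{k+1}=\K\Nc(w_k),\qquad\text{where }\ \Nc(w)=\Phi+F(Z+w)-F(Z)-Vw .
\end{equation}

\begin{theorem}\label{th-error}
Set $\beta=1/(12d)$. Assume that $Z$, $\Phi$ and all the $w_k$ belong to $\Sc$, and that
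\begin{equation}\label{small}
\|\Phi\|_{L^2H^{-1/2}}\prec N^{-1/12},\qquad[F'(Z)-V]\prec N^{-\beta}.
\end{equation}
Let $\varepsilon>0$. With probability tending to one as $N\to\infty$, problem \eqref{weq} has a smooth solution on $[0,\tau]$, and
$$
|w|_\infty\le N^\varepsilon,\qquad\|w\|_{L^2L^2}\le N^{-1/13}.
$$
\end{theorem}

\subsubsection{Proof of Theorem \ref{th-error}}

The iteration contracts in $\Y$. We stop it after finitely many steps and estimate the remainder in a stronger norm.

\begin{proof}
We have $\Nc(w)-\Nc(w')=Q(w,w')(w-w')$, with
$$
Q(w,w')=\int_0^1F'\big(Z+w'+r(w-w')\big)\,dr-V .
$$
By \eqref{mult},
\begin{equation}\label{Qbound}
[Q(w,w')]\le[F'(Z)-V]+M\big(1+|Z|_\infty+|w|_\infty+|w'|_\infty\big)^{2n+1}\big(\|w\|_{L^2L^2}+\|w'\|_{L^2L^2}\big)^{1/d}.
\end{equation}
We claim that
\begin{equation}\label{contraction}
\|w_{k+1}-w_k\|_\Y\prec N^{-1/12-k\beta},\qquad k\ge0 .
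\end{equation}
For $k=0$ this follows from \eqref{small}. If it holds for the indices below $k$, then $\|w_k\|_\Y+\|w_{k-1}\|_\Y\prec N^{-1/12}$. Hence $[Q(w_k,w_{k-1})]\prec N^{-\beta}$ by \eqref{Qbound}, which gives \eqref{contraction} for the index $k$.

The residual $f_k=\Nc(w_k)-\Nc(w_{k-1})$ belongs to $\Sc$, and $\|f_k\|_{L^\infty L^2}\prec N^{-k\beta}$ by \eqref{contraction}. Interpolation between $L^2$ and $H^{2d}$ yields
\begin{equation}\label{residual}
\|f_k\|_{L^\infty H^d}\prec N^{d-k\beta/2}.
\end{equation}

Fix $k$, to be chosen below, and set $U=Z+w_k$. We work on the event where the finitely many bounds $\prec$ that we use hold with an extra factor $N^{\varepsilon'}$, for a sufficiently small $\varepsilon'>0$. Its probability tends to one. On this event, for large $N$, we have $\sup_t\|U(t)\|_{C^d}\le M\|U\|_{L^\infty H^{2d}}\le N^{2d+1}$. Let $w$ be the maximal solution of \eqref{weq}. The difference $z=w-w_k$ vanishes at $t=0$ and solves
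\begin{equation}\label{zeq}
\dot z=Az+Vz+Q(w,w_k)z+f_k=Az+F(U+z)-F(U)+f_k .
\end{equation}
Consider an interval $[0,t_*]$ on which $|z|\le N^{-1}$. On it, \eqref{Qbound} gives $[Q(w,w_k)]\le N^{-\beta/2}$. The first form of \eqref{zeq} then gives $\|z\|_\Y\le M\|f_k\|_{L^2L^2}$ for large $N$. The second form, with Lemma \ref{lem-smooth} and \eqref{tame}, gives
$$
\|z\|_{L^\infty H^{l+1/2}}+\|z\|_{L^2H^{l+1}}\le MN^{2n(2d+1)}\|z\|_{L^2H^l}+M\|f_k\|_{L^2H^l},\qquad l=0,\dots,d .
$$
Therefore $\|z\|_{L^\infty H^d}\le N^\alpha\|f_k\|_{L^\infty H^d}$, where $\alpha$ depends on $d$ and $n$ but not on $k$. We choose $k$ so that $k\beta/2>\alpha+d+3$. By \eqref{residual}, $|z|\le N^{-2}$ on $[0,t_*]$. By continuity, $w$ exists on $[0,\tau]$ and $|w-w_k|_\infty\le N^{-2}$. The conclusion follows from $|w_k|_\infty\prec1$ and $\|w_k\|_\Y\prec N^{-1/12}$.
\end{proof}

\subsection{Multiplication by a phase}\label{sub-phase}

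\subsubsection{Statement of the main result}

\begin{theorem}\label{th-phase}
Let $v_0\in C^\infty(\Man)$, let $\phi$ be an admissible phase and let $\varepsilon_0>0$. There are $\tau\in(0,\varepsilon_0)$ and a smooth solution of \eqref{eq} on $[0,\tau]$, with a smooth control supported in $\omega$, such that
$$
u(0)=v_0,\qquad\|u(\tau)-e^{i\phi}v_0\|_m<\varepsilon_0 .
$$
\end{theorem}

\subsubsection{Proof of Theorem \ref{th-phase}}

Let $(g_j)$ be independent standard complex Gaussian variables. Choose a real $\psi\in C_c^\infty(0,1)$ with $(2\pi)^{-d}\int_{\mathbb R^d}\psi(|\xi|)^2d\xi=1$, and set
$$
W(t,x)=N^{-d/2}\sum_j\psi(\lambda_j/N)\,g_j\,e^{-i\lambda_j^2t}e_j(x).
$$
Then $\dot W=i\Delta W$. At most $MN^d$ variables $g_j$ occur, so $|g|\prec N^{d/2}$. If $B$ is a pseudodifferential operator of order zero, it follows that $BW$ satisfies \eqref{S2}. Its mean is zero, hence $BW\in\Sc$ by Lemma \ref{lem-conc}.

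The rotations $g_j\mapsto e^{i\lambda_j^2r}g_j$, $r\in\mathbb R$, preserve the Gaussian measure. Let $\mathcal R$ be the real vector field in $g$ which generates them, and put $\D=\partial_t+\mathcal R$. This derivation commutes with $\partial_t-A$ and with conjugation, and
\begin{equation}\label{stationary}
\D(BW)=0,\qquad\E\,\D\Psi=\partial_t\E\Psi .
\end{equation}
Let $\Sc^\infty$ be the algebra of the fields $\Psi$ such that $\D^j\Psi\in\Sc$ for all $j\ge0$. It contains the fields $BW$ and the fixed smooth functions of $(t,x)$.

\begin{proposition}\label{prop-stationary}
If $\Psi\in\Sc^\infty$ vanishes near $t=0$, then $\K\Psi$ has the same two properties.
\end{proposition}

\begin{proof}
The field $z=\K\Psi$ vanishes near $t=0$, and
$$
\D^jz=\K\Big(\D^j\Psi+\sum_{i<j}\binom ji(\partial_t^{j-i}V)\D^iz\Big).
$$
By induction, each $\D^jz$, and the source in this formula, satisfies \eqref{S2}. Let $y=\E z$. By \eqref{criterion} and \eqref{stationary}, it remains to prove that $|\partial_t^jy|_\infty\prec1$ for all $j$.

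By \eqref{stationary} we already know that $\|\partial_t^jy\|_{L^\infty L^2}\prec1$ and $|\partial_t^j\E\Psi|_\infty\prec1$ for all $j$. Moreover,
$$
A\,\partial_t^jy=\partial_t^j\big(\dot y-Vy-\E\Psi\big).
$$
The operator $A$ is elliptic of order two, so $\|f\|_{W^{2,r}}\le M(\|Af\|_{L^r}+\|f\|_{L^r})$ for $1<r<\infty$. Thus, if all the $\partial_t^jy$ are $\prec1$ in $L^\infty L^r$, they are all $\prec1$ in $L^\infty W^{2,r}$. Starting from $r=2$, finitely many Sobolev embeddings lead to $L^\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-phase}]
\emph{1. The averaged equation.} For $\sigma\ge0$, $v\in\mathbb C$ and a standard complex Gaussian variable $\gamma$, let $H(\sigma,v)=\E F(v+\sqrt\sigma\gamma)$. This is a polynomial in $\sigma$, $v$, $\bar v$. If $G_n$ is the leading coefficient of $G$, the identity $\E|\gamma|^{2n}=n!$ gives
$$
H(\sigma,v)=-i\kappa\sigma^nv+(\text{terms of degree at most $n-1$ in $\sigma$}),\qquad\kappa=(n+1)!\,G_n\ne0 .
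$$
Let $a$ be associated with $\phi$ by \eqref{admissible}. For a large $\lambda>0$ with $\kappa\lambda\in2\pi\mathbb Z$, put
$$
a_\lambda=1-\frac a{n\kappa\lambda}>0,\qquad\rho(x)=\int_{S_x\Man}a_\lambda\,d\xi=1-\frac{\phi(x)}{n\kappa\lambda}.
$$
Then $e^{-i\kappa\lambda\rho^n}\to e^{i\phi}$ in $C^\infty(\Man)$ as $\lambda\to\infty$. We fix $\lambda$ so that $\|(e^{-i\kappa\lambda\rho^n}-e^{i\phi})v_0\|_m<\varepsilon_0/3$.

Choose a real $\theta_0\in C_c^\infty(0,1/2)$ with $\int\theta_0^{2n}=\lambda$, and let $\theta(t)=\tau^{-1/(2n)}\theta_0(t/\tau)$. Then $\int_0^\tau\theta^{2n}=\lambda$, while $\int_0^\tau\theta^{2j}=O(\tau^{1/n})$ for $0\le j<n$. Consider
\begin{equation}\label{averaged}
\dot v=Av+H(\theta^2\rho,v),\qquad v(0)=v_0 .
\end{equation}
The function $\exp(-i\kappa\rho^n\int_0^t\theta^{2n})v_0$ is bounded in every $H^l$, uniformly in $\tau$. It solves \eqref{averaged} up to an error $O(\tau^{1/n})$ in $L^1H^m$. The Lipschitz constant of $H(\theta^2\rho,\cdot)$ on a bounded subset of $H^m$ has an integral over $(0,\tau)$ which is bounded uniformly in $\tau$. By Gronwall's lemma we can thus fix $\tau<\varepsilon_0$ such that \eqref{averaged} has a smooth solution on $[0,\tau]$, with
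\begin{equation}\label{vtau}
\|v(\tau)-e^{i\phi}v_0\|_m<2\varepsilon_0/3 .
\end{equation}
From now on only $N$ varies.

\emph{2. The random wave.} Let $B$ be a classical operator of order zero with principal symbol $\sqrt{a_\lambda}$, and let $P=\theta BW$. The variable $BW(t,x)$ is a centred circular Gaussian. Its variance $\rho_N(x)$ is $N^{-d}$ times the value at $(x,x)$ of the kernel of $B\psi^2(\sqrt{-\Delta}/N)B^*$. This is a semiclassical operator with parameter $1/N$ and principal symbol $a_\lambda\psi^2(|\xi|)$, see \cite[Chapter 14]{Zw}. Hence
\begin{equation}\label{weyl}
|\rho_N-\rho|_\infty\le M/N .
\end{equation}
Take $\chi_1\in C_c^\infty(\omega)$ equal to $1$ near $\operatorname{supp}\chi$. We have $\dot P-i\Delta P=h_1+P_1$, where
$$
h_1=i\theta\chi_1[B,\Delta]W,\qquad P_1=\dot\theta BW+i\theta(1-\chi_1)[B,\Delta]W .
$$
Since $(1-\chi_1)X\sqrt{a_\lambda}=0$, the operator $(1-\chi_1)[B,\Delta]$ has order zero. Thus $P$ and $P_1$ belong to $\Sc^\infty$ and have mean zero.

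\emph{3. The exact solution.} We apply Theorem \ref{th-error} with
$$
Z=v+P,\qquad\Phi=F(Z)-H(\theta^2\rho,v)-P_1,\qquad V=D_vH(\theta^2\rho,v).
$$
The fields $Z$ and $\Phi$ belong to $\Sc^\infty$, and $\Phi$ vanishes near $t=0$ because $H(0,v)=F(v)$. By Proposition \ref{prop-stationary} and induction, all the iterates \eqref{iterates} belong to $\Sc^\infty$. Next, $\E F(Z)=H(\theta^2\rho_N,v)$ and $\E F'(Z)=D_vH(\theta^2\rho_N,v)$. By \eqref{weyl}, the field $\Phi$ and the coefficients of $F'(Z)-V$ have means $O(1/N)$. The second part of Lemma \ref{lem-conc} gives \eqref{small}.

For each $\varepsilon>0$ and each large $N$, we can therefore choose a value of $g$ for which the conclusion of Theorem \ref{th-error} holds. The function $u=v+P+w$ starts from $v_0$ and solves \eqref{eq} with
$$
h=h_1-C^*C(v+w),
$$
which is smooth and supported in $\omega$. On $[\tau/2,\tau]$ we have $u-v=w$, and both $u$ and $v$ solve \eqref{damped}. The second part of Lemma \ref{lem-smooth} gives
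$$
\|u(\tau)-v(\tau)\|_m\le MN^{2n(m+1)\varepsilon-1/13}.
$$
We take $\varepsilon$ small and then $N$ large, and conclude by \eqref{vtau}.
\end{proof}

\subsection{Decay after a random phase}\label{sub-decay}

\subsubsection{Statement of the main result}

\begin{theorem}\label{th-decay}
Let $v_0\in C^\infty(\Man)$, $\tau>0$ and $\varepsilon_0>0$. There is an admissible phase $\phi$ such that the solution of \eqref{damped} with $u(0)=e^{i\phi}v_0$ is smooth on $[0,\tau]$ and satisfies $\|u(\tau)\|_m<\varepsilon_0$.
\end{theorem}

By continuous dependence, the same conclusion holds for all smooth initial states close to $e^{i\phi}v_0$ in $H^m$. Theorem \ref{th-phase} allows us to reach such a state from $v_0$. This gives the result used in Section \ref{sec-exact}.

\begin{corollary}\label{cor-approx}
For every $\varepsilon_0>0$, every smooth state can be steered into the ball $\|u\|_m<\varepsilon_0$ in time less than $\varepsilon_0$. The trajectory and the control are smooth in space and piecewise smooth in time, and the control is supported in $\omega$.
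\end{corollary}

\subsubsection{Proof of Theorem \ref{th-decay}}

Let $\vartheta\in C_c^\infty(-1,1)$ be nonnegative, with integral one. For $b\in C^\infty(S\Man;\mathbb R)$, set
\begin{equation}\label{J}
a_b(\xi)=\int_{\mathbb R}\vartheta\Big(\int_0^t\chi^2(\varphi_r\xi)\,dr\Big)b(\varphi_t\xi)\,dt,\qquad Jb(x)=\int_{S_x\Man}a_b\,d\xi .
\end{equation}
By \eqref{chi}, only the times $|t|\le L$ contribute. The formula for $a_b(\varphi_{t'}\xi)$ is obtained by replacing $\int_0^t$ with $\int_{t'}^t$. Hence $Xa_b$ is a multiple of $\chi^2$, and $Jb$ is an admissible phase. Also, a change of variable in $t$ shows that
\begin{equation}\label{Jone}
J(\chi^2)=1 .
\end{equation}
Let $(b_j)$ be a real orthonormal basis of eigenfunctions of the Laplacian of $S\Man$ for the Sasaki metric, with frequencies $\nu_j\ge0$. With independent standard real Gaussian variables $g_j$, we define the admissible phase
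$$
\zeta=N^{-(d-1)/2}\sum_{N/\ln N\le\nu_j\le N}g_j\,Jb_j,\qquad\text{and we set}\qquad Z_0=e^{i(\ln N)\zeta}\,v_0 .
$$

\begin{proposition}\label{prop-screen}
We have $Z_0\in\Sc$. Moreover, let $k$ be odd, and let $\mathcal B$ be a bounded complex $k$-linear map from $(H^d)^k$ to $C([0,\tau];H^d)$, independent of $N$. Then
\begin{equation}\label{mean}
\big|\E\,\mathcal B(Z_0,\overline{Z_0},Z_0,\dots,\overline{Z_0},Z_0)\big|_\infty\le M/N .
\end{equation}
\end{proposition}

\begin{proof}
By the first part of Lemma \ref{lem-ray},
$$
\|g'\cdot\nabla_g\zeta\|_0\le MN^{-(d-1)/2}(N/\ln N)^{-1/2}|g'| ,
$$
which gives the last bound in \eqref{S2}. By the second part, $\E\zeta(x)^2\le M$, so $\|\zeta\|_0\prec1$. The operator $J$ is bounded from $H^l(S\Man)$ to $H^l(\Man)$ for $l\in\mathbb N$, and $|g|\prec N^d$. Hence $\|\zeta\|_l\prec N^{l+d}$. Interpolation between $L^2$ and $H^{jl}$, with $j$ arbitrarily large, improves this to $\|\zeta\|_l\prec N^l$. Since $\E\zeta=0$, Lemma \ref{lem-conc} shows that $\zeta\in\Sc$. Now $\ln N\prec1$, and $\|e^{if}\|_l\le M(1+|f|_\infty)^l(1+\|f\|_l)$ for real $f$. With the chain rule in $g$, this gives $Z_0\in\Sc$.

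By the last two parts of Lemma \ref{lem-ray}, for large $N$, the variance of $\zeta(x_1)-\zeta(x_2)+\dots+\zeta(x_k)$ is at least $c_k/2$, for all $x_1,\dots,x_k$. The function
$$
K(x_1,\dots,x_k)=\E\big[Z_0(x_1)\overline{Z_0(x_2)}\cdots Z_0(x_k)\big]
$$
therefore satisfies $|K|\le M\exp(-c_k(\ln N)^2/4)$. Let $\boldsymbol\Lambda=\Lambda\otimes\dots\otimes\Lambda$ on $\Man^k$. We expand each argument of $\mathcal B$ in the basis $(e_j)$. Since $\sum_j(1+\lambda_j^2)^{-d}<\infty$, the Cauchy--Schwarz inequality bounds the left-hand side of \eqref{mean} by
$$
M\|\boldsymbol\Lambda^{2d}K\|_{L^2}\le M\|K\|_{L^2}^{1/2}\|\boldsymbol\Lambda^{4d}K\|_{L^2}^{1/2}\le M\|K\|_{L^2}^{1/2}\big(\E\|Z_0\|_{4d}^k\big)^{1/2}.
$$
The last factor grows polynomially in $N$, while $\|K\|_{L^2}$ decays faster than any power.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-decay}]
We apply Theorem \ref{th-error} with $Z(t)=\T_tZ_0$, $\Phi=F(Z)$ and $V=0$. The iteration becomes $w_{k+1}=\K F(Z+w_k)$. Each monomial of $F$ contains one more factor $u$ than factors $\bar u$, the operators $\T_t$ and $\K$ are complex linear, and $H^d$ is an algebra. By induction, $Z$ and each $w_k$ are therefore finite sums of terms of the form appearing in \eqref{mean}. Their means are bounded, and \eqref{criterion} shows successively that $Z,w_1,w_2,\dots$ belong to $\Sc$.

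By \eqref{mean} with $k=1$ and Lemma \ref{lem-conc}, we have $\|Z_0\|_{-1/2}\prec N^{-1/12}$. Lemma \ref{lem-smooth} with $\sigma=-1/2$ gives $\|Z\|_{L^2L^2}\prec N^{-1/12}$. Since $G(0)=0$, we have $|F(Z)|+|F'(Z)|\le M(1+|Z|)^{2n}|Z|$. With \eqref{mult}, this proves \eqref{small}.

Thus, with probability tending to one, $u=Z+w$ is a smooth solution of \eqref{damped} on $[0,\tau]$, with $u(0)=Z_0$, $|u|_\infty\le2N^\varepsilon$ and $\|u\|_{L^2L^2}\le2N^{-1/13}$. The second part of Lemma \ref{lem-smooth}, with $v=0$, gives
$$
\|u(\tau)\|_m\le MN^{2n(m+1)\varepsilon-1/13}.
$$
We take $\varepsilon$ small, then $N$ large, and finally $\phi=(\ln N)\zeta$ for one suitable value of $g$.
\end{proof}

\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\begin{lemma}\label{lem-smooth}
The operator $A$ generates a strongly continuous semigroup on each $H^\sigma$, $\sigma\in\mathbb R$. Moreover:
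\begin{enumerate}
\item On any interval $[t_0,t_1]\subset[0,\tau]$, the solutions of \eqref{linear} satisfy
$$
\|z\|_{L^\infty H^\sigma}+\|z\|_{L^2H^{\sigma+1/2}}\le M\big(\|z(t_0)\|_\sigma+\|\Psi\|_{L^2H^{\sigma-1/2}}\big),
$$
with $M$ independent of $t_0$ and $t_1$.
\item If $u$ and $v$ are smooth solutions of \eqref{damped} on $[\tau/2,\tau]$, then, with norms on this interval and $M$ independent of $u$,
$$
\|u(\tau)-v(\tau)\|_m\le M(1+|u|_\infty)^{2n(m+1)}\|u-v\|_{L^2L^2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $-\chi\Lambda\chi$ is dissipative and has relative bound zero with respect to $i\Delta$. Hence $A$ generates a contraction semigroup on $L^2$. Since $\Lambda^\sigma A\Lambda^{-\sigma}-A$ is bounded on $L^2$, it also generates a semigroup on $H^\sigma$.

1. Choose $0<c_0<\min e^{-q}$ and an operator $Q_0$ with principal symbol $(e^{-q}-c_0)^{1/2}$. Let $Q=\Lambda^\sigma(c_0+Q_0^*Q_0)\Lambda^\sigma$, so that $\langle Qz,z\rangle$ is equivalent to $\|z\|_\sigma^2$. The operator $QA+A^*Q$ has order $2\sigma+1$ and principal symbol $-2|\xi|^{2\sigma+1}e^{-q}(Xq+\chi^2)$. By \eqref{escape} and G\aa rding's inequality, there is $c>0$ such that
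$$
\frac d{dt}\langle Qz,z\rangle\le-c\|z\|^2_{\sigma+1/2}+M\|z\|_\sigma^2+M\|\Psi\|_{\sigma-1/2}\|z\|_{\sigma+1/2}.
$$
Young's inequality and Gronwall's lemma give the estimate.

2. Let $z=u-v$, and choose $\tau/2=t_0<t_1<\dots<t_{m+1}<\tau$. We multiply $z$ by a smooth function of time which vanishes at $t_l$ and equals $1$ on $[t_{l+1},\tau]$. The first part, with $\sigma=l+1/2$ and $V=0$, and \eqref{tame} give
$$
\|z(\tau)\|_{l+1/2}+\|z\|_{L^2(t_{l+1},\tau;H^{l+1})}\le M(1+|u|_\infty)^{2n}\|z\|_{L^2(t_l,\tau;H^l)} .
$$
We combine these inequalities for $l=0,\dots,m$.
\end{proof}

\begin{lemma}\label{lem-conc}
Let the random field $\Psi$ satisfy \eqref{S2}.
\begin{enumerate}
\item We have $|\Psi-\E\Psi|_\infty\prec1$.
\item If also $|\E\Psi|_\infty\le M/N$, then multiplication by $\Psi$ satisfies
$$
\sup_t\|\Psi(t)\|_{\mathcal L(H^{1/2},H^{-1/2})}\prec N^{-1/12}.
$$
In particular, $\|\Psi\|_{L^\infty H^{-1/2}}\prec N^{-1/12}$.
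\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tilde\Psi=\Psi-\E\Psi$. The Maurey--Pisier inequality \cite{Pis} states that $\E|Y-\E Y|^r\le M_r\E|\nabla_gY|^r$ for $1\le r<\infty$, with $M_r$ independent of the dimension of $g$. We apply it to $Y=\langle\Psi(t),f\rangle$, with $f$ deterministic, on a time grid of step $N^{-2-d}$. Between grid points we use the bound on $\dot\Psi$. We obtain, uniformly in $f$,
\begin{equation}\label{conc}
\sup_t|\langle\tilde\Psi(t),f\rangle|\prec N^{-d/2}\|f\|_0 .
\end{equation}

1. Let $R=N^{1+\varepsilon}$. We take for $f$ the kernel of $\Pi_R$ at $x$, whose norm is at most $MR^{d/2}$. This gives $\sup_t|\Pi_R\tilde\Psi(t,x)|\prec N^{\varepsilon d/2}$, uniformly in $x$. The Lipschitz constant of $\Pi_R\tilde\Psi$ in $x$ is $\prec N^{d+2}$, so a polynomial net in $\Man$ yields $|\Pi_R\tilde\Psi|_\infty\prec N^{\varepsilon d/2}$. For $l$ large, we also have
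$$
|(I-\Pi_R)\tilde\Psi|_\infty\le MR^{d-l}\|\tilde\Psi\|_{L^\infty H^l}\prec R^dN^{-\varepsilon l}\le1 .
$$
Since $\varepsilon>0$ is arbitrary, the claim follows.

2. It suffices to treat $\tilde\Psi$. Let $R=N^{1/6}$. From $H^{1/2}$ to $H^{-1/2}$, the operator $\tilde\Psi-\Pi_R\tilde\Psi\Pi_R$ has norm at most $2R^{-1/2}|\tilde\Psi|_\infty\prec N^{-1/12}$. The operator $\Pi_R\tilde\Psi\Pi_R$ is a matrix of size at most $MR^d$. By \eqref{conc}, its entries $\langle\tilde\Psi,e_je_k\rangle$ are $\prec N^{-d/2}R^{d/2}$. Its norm is thus $\prec R^{3d/2}N^{-d/2}=N^{-d/4}$. For the last assertion, apply the multiplication operator to the function $1$.
\end{proof}

\begin{lemma}\label{lem-ray}
Let $J$ be defined by \eqref{J}.
\begin{enumerate}
\item The operator $J$ is bounded from $H^{-1/2}(S\Man)$ to $L^2(\Man)$.
\item For $R\ge1$ and $x\in\Man$, we have $\sum_{\nu_j\le R}|Jb_j(x)|^2\le MR^{d-1}$.
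\item For each odd $k$ there is $c_k>0$ such that, for large $N$ and all $x_1,\dots,x_k\in\Man$,
$$
\sum_{\nu_j\le N}\big|Jb_j(x_1)-Jb_j(x_2)+\dots+Jb_j(x_k)\big|^2\ge c_kN^{d-1}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
1. The flow preserves the volume of $S\Man$. Hence $J^*$ is a weighted ray transform
$$
I_\alpha f(\xi)=\int\alpha(t,\xi)f(\varphi_t\xi)\,dt,\qquad\alpha\in C_c^\infty(\mathbb R\times S\Man).
$$
We first show that every such operator maps $H^{-1/2}(\Man)$ to $L^2(S\Man)$. Using a partition of unity in $t$, and composing with the flow at fixed times, we may assume that $|t|$ is less than a quarter of the injectivity radius on the support of $\alpha$. Then
$$
I_\alpha^*I_\alpha f(x)=\int_{S_x\Man}\int\tilde\alpha(t,\xi)f(\varphi_t\xi)\,dt\,d\xi ,
$$
where $\tilde\alpha$ is smooth and $|t|$ is less than half of the injectivity radius on its support. In normal coordinates $y$ centred at $x$, the kernel is $|y|^{1-d}$ times a smooth function of $(x,|y|,y/|y|)$. Such an operator is pseudodifferential of order $-1$, see \cite{FSU}. Therefore $\|I_\alpha f\|_{L^2}^2\le M\|f\|_{-1/2}^2$.

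The first derivatives of $I_\alpha f$ are finite sums of weighted ray transforms of $f$ and of its first derivatives. Hence $I_\alpha$ also maps $H^{1/2}$ to $H^1$. By interpolation it maps $L^2$ to $H^{1/2}$, and the assertion follows by duality.

2. We have $Jb(x)=\int b\,d\mu_x$, where $\mu_x$ is the image of a bounded nonnegative density on $[-L,L]\times S_x\Man$ under $(t,\xi)\mapsto\varphi_t\xi$. This map into $S\Man$ is an immersion, even at conjugate points, because $X$ is not tangent to the fibres. By compactness, $\mu_x$ gives mass at most $Mr^d$ to each ball of radius $r$, uniformly in $x$. The manifold $S\Man$ has dimension $2d-1$, so its heat kernel at time $R^{-2}$ is at most $MR^{2d-1}e^{-cR^2\operatorname{dist}^2}$. It follows that
$$
\sum_je^{-\nu_j^2/R^2}|Jb_j(x)|^2\le MR^{2d-1}\iint e^{-cR^2\operatorname{dist}(\xi,\xi')^2}d\mu_x(\xi)\,d\mu_x(\xi')\le MR^{d-1}.
$$

3. In this step $M$ may depend on $k$. Let $\mu=\mu_{x_1}-\mu_{x_2}+\dots+\mu_{x_k}$ and $\hat\mu_j=\int b_j\,d\mu$. For small $r$, the support of $\mu$ is covered by $Mr^{-d}$ balls of radius $r$. Its $r$-neighbourhood thus has volume at most $Mr^{d-1}$. Take a cut-off supported in this neighbourhood, equal to $1$ on the support of $\mu$, with derivatives of order $l$ bounded by $M_lr^{-l}$. Let $b$ be its product with $\chi^2$. By \eqref{Jone}, and because $k$ is odd,
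$$
\sum_j\hat\mu_j\langle b,b_j\rangle=\int b\,d\mu=1,\qquad\|b\|_{L^2}\le Mr^{(d-1)/2},\qquad\|b\|_{H^d}\le Mr^{-(d+1)/2}.
$$
By the second part and a dyadic summation, $\sum_{\nu_j>N}\nu_j^{-2d}\hat\mu_j^2\le MN^{-d-1}$. The terms with $\nu_j>N$ therefore contribute at most $M(Nr)^{-(d+1)/2}$ to the sum above. This is at most $1/2$ if $r=r_0/N$, with $r_0$ large and independent of $N$. The Cauchy--Schwarz inequality then gives
$$
\frac12\le M\Big(\frac{r_0}N\Big)^{(d-1)/2}\Big(\sum_{\nu_j\le N}\hat\mu_j^2\Big)^{1/2},
$$
which is the required bound.
\end{proof}

\end{document}
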